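\documentclass{amsart}
\usepackage{amssymb}

\newtheorem{thrm}{Theorem}[section]
\newtheorem{prpstn}[thrm]{Proposition}
\newtheorem{lmm}[thrm]{Lemma}
\newtheorem{crllr}[thrm]{Corollary}
\theoremstyle{definition}
\newtheorem{fact}[thrm]{Fact}
\newtheorem{rmrk}[thrm]{Remark}

\def\FS{\mathcal{FS}}
\def\Out{\mathsf{Out}}
\def\pos{\mathsf{pos}}
\def\inv{^{-1}}
\let\phi\varphi

\begin{document}

\title{On the exact distance between two free splittings of a free group}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass{20E05, 20F10, 20F65, 57K20}
\keywords{free groups, free splittings, equations in groups, algorithms,
translation length}

\begin{abstract}
We show that distances in the free splitting complex of a free group can
be computed, by reducing the problem to equations in a right-angled Artin
group. We also answer a question of Handel and Mosher in the negative. In
every rank $n\ge4$, some outer automorphism acts loxodromically on this
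complex although none of its powers has a geodesic axis. In every even
rank $n\ge14$, the translation lengths of fully irreducible outer
automorphisms are dense modulo~1. In particular they have no common
denominator, in contrast with Bowditch's theorem on the curve graph.
\end{abstract}

\maketitle

A free group $F$ can be written as a free product in many ways, and much
of its algorithmic theory consists in recognizing and comparing these
decompositions. Recognition is well understood. Silva and Weil \cite{SW}
gave a graph-theoretic algorithm that decides whether a subgroup is a free
factor of $F$ and, if so, finds a complement. Roig, Ventura and Weil
\cite{RVW} then solved this decision problem in polynomial time.

Comparison leads to a geometric object. Take the decompositions of $F$ as
a free product of two factors, or as an HNN extension over the trivial
group, and join two of them when they have a common refinement. The result
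is the \emph{free splitting graph} $\FS$, also known as the sphere graph.
Handel and Mosher \cite{HM1} proved that it is Gromov hyperbolic, and it
is one of the main substitutes, in the study of $\Out(F)$, for the curve
graph of a surface.

Most of what is known about $\FS$ holds up to bounded or multiplicative
errors. For the curve graph, there are also two basic exact results.
Distances can be computed \cite{Leasure,Shackleton}. Moreover, a bounded
power of every pseudo-Anosov map preserves a bi-infinite geodesic, so that
translation lengths are rational with a common denominator
\cite{Bowditch}. Handel and Mosher \cite{HM3}, \cite[Question~2]{HM4}
asked whether the second result holds for the loxodromic elements of
$\Out(F)$ acting on $\FS$.

We prove that the first result carries over to $\FS$ and that the second
one does not.

\begin{itemize}
\item Distances in $\FS$ are computable (Corollary~\ref{distance}). More
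generally, one can decide any finite system of compatibility conditions
between known and unknown splittings (Theorem~\ref{decide}).
\item In every rank $n\ge4$, there is a loxodromic element none of whose
powers has a geodesic axis (Theorem~\ref{noaxis}).
\item In every even rank $n\ge14$ and for every large integer $L$, there
is a fully irreducible element whose translation length lies strictly
between $L$ and $L+O(1/L)$ (Theorem~\ref{denominators}). Thus there is no
uniform power and no common denominator, even for fully irreducible
elements.
\end{itemize}

The difficulty in computing distances is that $\FS$ is not locally finite.
We encode a whole path as a single homomorphism from $F$ to a right-angled
Artin group. The unknown splittings along the path come from unknown bases
of $F$, but it turns out that injective homomorphisms serve as well as
bases, and injectivity can be certified in a finite quotient. What remains
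is a system of equations. This is done in Sections~\ref{families}
and~\ref{computing}. In Section~\ref{axes}, the same encoding turns paths
in $\FS$ into sequences of arcs on a surface, where we build our examples.

We make no claim that the algorithm is practical. We also leave open
whether each individual translation length is rational.

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Background}

Throughout, $F$ is a free group of rank $n\ge3$ with basis $A$, and
$\partial F$ is its space of ends. Actions on trees are without
inversions.

\subsection{On free splittings}

A \emph{free splitting} is a minimal action of $F$, with trivial edge
stabilizers, on a simplicial tree that is not a point. It is a
\emph{one-edge splitting} if there is a single orbit of edges. It is then
the Bass--Serre tree of a free product $F(A_1)*F(A_2)$, or of an HNN
extension of $F(A_1)$ over the trivial group with stable letter $t$. As
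an input to an algorithm, it is given by the basis $A_1\sqcup A_2$ or
$A_1\sqcup\{t\}$. Such a basis can be computed from generators of the
vertex groups \cite{SW}.

Two splittings are \emph{compatible} if both are obtained from a third one
by collapsing orbits of edges. The vertices of $\FS$ are the one-edge
splittings up to equivariant isomorphism, and distinct compatible
splittings are adjacent. This graph is connected. We write $d$ for its
distance, and $\|u\|_S$ for the translation length of $u\in F$ in a
tree~$S$.

Each edge of a free splitting divides $\partial F$ into two non-empty
clopen sets, its \emph{sides}. Two edges of the same splitting, or of
compatible splittings, are \emph{nested}: a side of one is disjoint from a
side of the other. A one-edge splitting is determined by the sides of any
one of its edges.

\begin{fact}\label{embed}
Let $F$ act on a tree $T$ with trivial edge stabilizers, and let $S$ be a
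one-edge splitting. An equivariant map $S\to T$ that sends edges to edges
is an isomorphism onto the minimal invariant subtree of $T$. Indeed, if
the edges $e$ and $ue$ have the same image, then $u$ fixes an edge of $T$,
so $u=1$.
\end{fact}

The \emph{translation length} of $\phi\in\Out(F)$ is
$\tau(\phi)=\lim_k d(S,\phi^kS)/k$, and $\phi$ is \emph{loxodromic} if
$\tau(\phi)>0$. A \emph{geodesic axis} of a loxodromic element is an
invariant bi-infinite geodesic. If $\phi^p$ has one ($p\ge1$), then
$d(S,\phi^pS)=p\,\tau(\phi)$ for some vertex $S$, and in particular
$p\,\tau(\phi)$ is an integer. Finally, $\phi$ is \emph{fully irreducible}
if no positive power of $\phi$ preserves the conjugacy class of a
non-trivial proper free factor.

\begin{rmrk}\label{models}
Handel and Mosher use the graph whose vertices are all the free splittings
and whose edges are the collapses. Along a geodesic of that graph,
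collapses and expansions alternate, and each locally minimal splitting can
be replaced by any of its one-edge collapses. So distances between
one-edge splittings are doubled, and a geodesic axis in their graph yields
one in $\FS$. Our negative answers therefore hold in both models.
\end{rmrk}

\subsection{Equations in graph groups}

A \emph{graph group}, or right-angled Artin group, is a group $G$ given by
a finite set of letters and by relations stating that certain pairs of
distinct letters commute. The same commutations define a \emph{trace
monoid} on the letters and their formal inverses. Each element of $G$ is
represented by a unique reduced trace. We use the following theorem of
Diekert and Muscholl \cite{DM}, see also \cite{DJK}.

\begin{thrm}\label{DM}
Suppose that we are given a graph group $G$, a finite system of equations
with constants over $G$, and a morphism $\mu$ from the trace monoid to a
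finite monoid. One can decide whether the system has a solution in which
$\mu$ takes prescribed values on the reduced traces of the unknowns.
\end{thrm}

For a letter $s$, let $G_s$ be the subgroup generated by the other
letters. Theorem~\ref{DM} allows us to require that an unknown lie in
$G_s$, since this means that $s^{\pm1}$ does not occur in its reduced
trace. It also allows us to prescribe the image of an unknown in a finite
quotient of $G$.

The group $G$ is an HNN extension of $G_s$ with stable letter $s$, over
the subgroup generated by the other letters that commute with $s$. We
denote its Bass--Serre tree by $T_s$. If $s$ and $s'$ do not commute, then
$G$ is a double HNN extension with stable letters $s$ and $s'$. Its
Bass--Serre tree has two orbits of edges, and collapses onto both $T_s$
and $T_{s'}$.

\subsection{On earlier work}

Algorithms for the distance in the curve graph were given by Leasure
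\cite{Leasure}, Shackleton \cite{Shackleton}, and Birman, Margalit and
Menasco \cite{BMM}, among others. They use surgery on curves to confine
some geodesic to a finite set. We know of no earlier algorithm for $\FS$.
In the free factor complex, Ascari \cite{Ascari} decides whether two
vertices are at distance 1, 2 or 3, and at distance 4 in a special case.
That complex is coarser than $\FS$, and its distances do not determine
those of $\FS$. Concerning translation lengths in $\FS$, Handel and Mosher
\cite{HM2,HM3} proved that the non-zero ones have a positive lower bound
in each rank.

Several of our tools are borrowed. Schaefer, Sedgwick and
\v{S}tefankovi\v{c} \cite{SSS} used equations over traces to describe
curves on a surface with prescribed disjointness. The passage from walls
to a graph group in Proposition~\ref{complete} is a form of the
constructions of Sageev \cite{Sageev} and of Haglund and Wise \cite{HW}.
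Projections from the sphere graph to the arc graph of a surface are due to
Hamenst\"adt and Hensel \cite{HH} and to Bowditch and Iezzi \cite{BI};
Proposition~\ref{arcs} is a variant that keeps track of one curve. Forcing
a geodesic through chosen vertices by means of large twists is a standard
use of the work of Masur and Minsky \cite{MM}, see for instance \cite{AT}.

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{A closer look at families of compatible splittings}
\label{families}

Let $P$ be a finite graph without loops. A \emph{realization} of $P$
assigns a one-edge splitting $S_i$ to each vertex $i$, in such a way that
$S_i$ and $S_j$ are compatible whenever $i$ and $j$ are adjacent. It is
\emph{proper} if moreover $S_i\ne S_j$ for adjacent $i$ and $j$.

We define a graph group $G(P)$. Each vertex $i$ contributes a set $E_i$ of
$n+1$ letters, one of which is called $s_i$. Distinct letters of the same
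$E_i$ do not commute. Letters from different sets commute, except for
$s_i$ and $s_j$ when $i$ and $j$ are adjacent. We write $G_i$ and $T_i$
for $G(P)_{s_i}$ and $T_{s_i}$, and we let $\pi_i\colon G(P)\to F(E_i)$ be
the homomorphism that erases the letters outside $E_i$.

A homomorphism $\Phi\colon F\to G(P)$ makes $F$ act on each $T_i$. We call
$\Phi$ \emph{admissible} if the following holds for every $i$.
\begin{itemize}
\item[(a)] The map induced by $\pi_i\Phi$ on $H_1(\,\cdot\,;\mathbb Z/2)$
is injective.
\item[(b)] The homomorphism $\chi_i\pi_i\Phi$ is onto, where $\chi_i$ maps
$F(E_i)$ to the symmetric group on three points by sending $s_i$ to
$(1\,2\,3)$ and the other letters to $(1\,2)$.
\end{itemize}

\begin{prpstn}\label{sound}
Let $\Phi$ be admissible. Then $F$ acts on each $T_i$ with trivial edge
stabilizers and without a fixed vertex. If $S_i$ is any one-edge collapse
of the minimal invariant subtree of $T_i$, then $(S_i)$ is a realization
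of $P$.
\end{prpstn}

\begin{proof}
By (a), the free group $\pi_i\Phi(F)$ has rank $n$. Since free groups of
finite rank are Hopfian, $\pi_i\Phi$ is injective. The stabilizers in
$G(P)$ of the edges of $T_i$ lie in the kernel of $\pi_i$, so their
stabilizers in $F$ are trivial. The image of $G_i$ under $\chi_i\pi_i$ has
order 2, so by (b), $\Phi(F)$ lies in no conjugate of $G_i$. Thus $F$
fixes no vertex.

If $i$ and $j$ are adjacent, let $T$ be the tree of the double HNN
extension with stable letters $s_i$ and $s_j$. Each of its edges survives
in $T_i$ or in $T_j$, so $F$ acts on $T$ with trivial edge stabilizers.
The minimal invariant subtree of $T$ is a free splitting that collapses
onto both $S_i$ and $S_j$.
\end{proof}

\begin{prpstn}\label{complete}
For every proper realization $(S_i)$ of $P$, there is an admissible
homomorphism $\Phi$ with the following properties.
\begin{itemize}
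\item[(1)] For each $i$, there is an equivariant map $S_i\to T_i$ that
sends edges to edges.
\item[(2)] For each $u\ne1$ in $F$, some conjugate of $\Phi(u)$ is
represented by a word which, for every $i$, has exactly $\|u\|_{S_i}$
occurrences of $s_i^{\pm1}$.
\end{itemize}
\end{prpstn}

\begin{proof}
Refine $S_i$ to a tree $R_i$ on which $F$ acts freely, with quotient
either a rose or two roses joined by an edge. Orient the orbits of edges
of $R_i$ and label them with distinct letters of $E_i$, using $s_i$ for
the orbit that survives in $S_i$. A \emph{wall} is an edge of one of the
$R_i$. Two distinct walls are \emph{dependent} if their labels are equal
or do not commute. Dependent walls are nested, and they define different
partitions of $\partial F$. Indeed, either they lie in the same $R_i$,
which has no vertex of degree 2, or they are edges of adjacent vertices of
$\FS$.

Three distinct points of $\partial F$ select a side of each wall, namely
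the side containing at least two of them. In each $R_i$, this orients all
edges towards the center of the tripod spanned by the three points. Hence
the selections made by two triples differ on finitely many walls. A
\emph{state} is a selection of one side of each wall that differs from
these on finitely many walls, and in which the selected sides of dependent
walls always intersect. The selection made by a triple is a state. So is
the majority vote of three states, because two majorities share a voter.

Let $\omega,\omega'$ be states. Consider two dependent walls on which they
differ, with sides $U$ and $V$ selected by $\omega$. Then $U$ meets $V$,
and the complement of $U$ meets that of $V$. Since the walls are nested,
one of $U,V$ is strictly contained in the other. List all the walls on
which $\omega$ and $\omega'$ differ, in an order that extends strict
inclusion of the sides selected by $\omega$. Write down their labels, with
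exponent $1$ if $\omega$ selects the side of the initial vertex and $-1$
otherwise. The relative order of dependent walls is forced, so this word
defines an element $[\omega,\omega']$ of $G(P)$ that does not depend on
the list. Clearly $[\omega',\omega]=[\omega,\omega']\inv$ and
$[u\omega,u\omega']=[\omega,\omega']$ for $u\in F$.

We claim that $[\omega,\omega'][\omega',\omega'']=[\omega,\omega'']$. Let
$\nu$ be the majority vote of the three states. On each wall where
$\omega$ and $\omega'$ differ, $\nu$ differs from exactly one of them.
Take two dependent such walls, with sides $U,V$ selected by $\omega$, and
suppose that $\nu$ differs from $\omega$ on the first and from $\omega'$
on the second. Then $\nu$ selects $V$ and the complement of $U$, so
$V\not\subseteq U$ and the first wall is listed before the second.
Therefore $[\omega,\omega']=[\omega,\nu][\nu,\omega']$. The same holds for
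the other two pairs of states, and the claim follows.

Fix a state $\omega$ given by a triple, and put
$\Phi(u)=[\omega,u\omega]$. By the claim, $\Phi$ is a homomorphism. If $v$
is the center of the triple in $R_i$, then $\pi_i\Phi(u)$ is the label of
the path from $v$ to $uv$. So $\pi_i\Phi$ reads the loops of the graph
$R_i/F$, whose edges have distinct labels. This gives (a). It also gives
(b): up to conjugation, the image of $\chi_i\pi_i\Phi$ contains a
transposition and a 3-cycle in the case of one rose, and two distinct
transpositions in the case of two roses.

Each triple determines a state $\omega'$, and also a vertex of $S_i$, the
image of its center in $R_i$. Every vertex of $S_i$ arises in this way,
and we send it to the vertex $[\omega,\omega']G_i$ of $T_i$. If two
triples give the same vertex of $S_i$, the word between their states has
no occurrence of $s_i^{\pm1}$. If they give adjacent vertices, it has
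exactly one. So our map is well defined and sends edges to edges. It is
equivariant since $[\omega,u\omega']=\Phi(u)[\omega,\omega']$. This
proves~(1).

For (2), let $\omega'$ be given by a triple containing both fixed points
of $u$. Its center lies on the axis of $u$ in every $R_i$. The word
defining $[\omega',u\omega']$ therefore has the required number of
occurrences of each $s_i^{\pm1}$, and it represents a conjugate of
$\Phi(u)$.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Computing the distance}\label{computing}

\subsection{Deciding whether a realization exists}

Let $S$ be a given one-edge splitting and let $i$ be a vertex of $P$. An
equivariant map $S\to T_i$ sending edges to edges is determined by the
image of one edge. Up to the action of $G(P)$, this image joins $G_i$ to
$s_i^\varepsilon G_i$ with $\varepsilon=\pm1$. So such a map exists if and
only if, for some $y\in G(P)$ and some $\varepsilon$,
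\begin{equation}\label{pin}
y\Phi(A_1)y\inv\subseteq G_i\quad\text{and}\quad
\begin{cases}
y\Phi(A_2)y\inv\subseteq s_i^{\varepsilon}G_is_i^{-\varepsilon}
&\text{for a free product,}\\
y\Phi(t)y\inv\in s_i^{\varepsilon}G_i&\text{for an HNN extension.}
\end{cases}
\end{equation}

\begin{thrm}\label{decide}
There is an algorithm which, given a finite graph $P$ and one-edge
splittings prescribed at some of its vertices, decides whether $P$ has a
realization with these prescribed values.
\end{thrm}

\begin{proof}
Consider the finitely many graphs $P'$ obtained by identifying vertices of
$P$ and deleting loops. A vertex of $P'$ inherits the prescriptions of all
its preimages. We claim that a realization exists if and only if, for some
$P'$, there is an admissible $\Phi\colon F\to G(P')$ that satisfies
\eqref{pin} for each prescription.

Given a realization, identify the vertices that carry the same splitting.
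This yields a proper realization of some $P'$, and
Proposition~\ref{complete} provides $\Phi$. Conversely, given $\Phi$,
Proposition~\ref{sound} provides a realization of $P'$, and hence of $P$.
It has the prescribed values by Fact~\ref{embed}.

A homomorphism $\Phi$ is the same thing as a tuple of unknowns
$(\Phi(a))_{a\in A}$. Conditions (a) and (b) depend only on the images of
these unknowns in an explicit finite quotient of $G(P')$. For each choice
of signs, the conditions \eqref{pin} are equations in these unknowns, in
one unknown $y$ per prescription, and in further unknowns constrained to
lie in the subgroups $G_i$. We are left with finitely many instances of
Theorem~\ref{DM}.
\end{proof}

\subsection{Deciding whether $d(S,S')\le m$}

The inequality $d(S,S')\le m$ holds exactly when the path with $m$ edges
has a realization with values $S$ and $S'$ at its ends. The proof above
also covers $m=0$, where one vertex carries two prescriptions. Testing
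$m=0,1,2,\ldots$ gives the following.

\begin{crllr}\label{distance}
There is an algorithm which, given $n$ and two one-edge splittings of the
free group of rank $n$, computes their distance in $\FS$.
\end{crllr}

Once the distance is known, a geodesic can be found by enumerating
sequences of splittings of that length and testing them for compatibility.

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Axes and translation lengths}\label{axes}

We now work on compact surfaces with boundary. Curves and arcs are simple
and essential, and curves are not peripheral. They are taken up to
isotopy, the ends of an arc being free to move in the boundary, and they
are drawn in minimal position. We say that $x$ \emph{crosses} $y$ if they
cannot be made disjoint, and that $x$ \emph{misses} $y$ otherwise. A
\emph{path of arcs} is a sequence in which each arc misses the next.

\subsection{From splittings to arcs}

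Let $\Sigma$ be a compact surface with one boundary component $c$ and with
fundamental group $F$. The lifts of an arc $x$ to the universal cover are
dual to a one-edge splitting $S(x)$, which determines $x$. Disjoint arcs
give compatible splittings. Here is a converse.

\begin{prpstn}\label{arcs}
Let $z$ be a two-sided curve in $\Sigma$, and let $S_0,\ldots,S_m$ be a
path in $\FS$ from $S(x_0)$ to $S(x_m)$. There is a path of arcs
$x_0,\ldots,x_m$ such that $x_j$ misses $z$ whenever $\|z\|_{S_j}=0$.
\end{prpstn}

\begin{proof}
Let $P$ be the path with $m$ edges, and let $\Phi$ be given by
Proposition~\ref{complete}. Let $Q$ be the presentation complex of $G(P)$,
with one square for each commutation. Let $H_j\subset Q$ consist of the
midpoint of the edge $s_j$ and of the midlines of squares that pass
through it. Then $H_j$ is two-sided, its lifts are dual to $T_j$, and
$H_j\cap H_{j+1}$ is empty.

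Choose a map $\Sigma\to Q$ that induces $\Phi$, that sends $c$ and $z$ to
the loops given by Proposition~\ref{complete}(2), and that is transverse
to each $H_j$. The preimage $M_j$ of $H_j$ is a compact 1-manifold,
disjoint from $M_{j+1}$. It is disjoint from $z$ if $\|z\|_{S_j}=0$.

Since $F$ acts on $T_j$ with trivial edge stabilizers, the closed
components of $M_j$ bound discs. Since $F$ fixes no vertex of $T_j$, some
component of $M_j$ is an essential arc $x'_j$. Finally $\|c\|_{S_0}=2$, so
$x'_0$ is the only component of $M_0$ that is not closed. Hence $S(x'_0)$
maps equivariantly to $T_0$, edge to edge, as does $S_0$. By
Fact~\ref{embed}, $S(x'_0)=S_0$, that is, $x'_0=x_0$. Similarly
$x'_m=x_m$.
\end{proof}

In particular, the translation length of the outer automorphism induced by
a homeomorphism of $\Sigma$ can be computed with paths of arcs.

\subsection{Lower bounds: chains of curves}\label{sec chains}

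In this subsection the surface is orientable. If $x$ and $y$ are arcs or
curves that cross a curve $\gamma$, we write $d_\gamma(x,y)$ for the
distance between their projections to the annulus around $\gamma$
\cite{MM}. We compute it in the double of the surface, where arcs become
curves. It is invariant under homeomorphisms and satisfies the triangle
inequality. There is a constant $K\ge4$ for which the following holds.
\begin{itemize}
\item[(T1)] If $x$ misses $y$, then $d_\gamma(x,y)\le2$.
\item[(T2)] If $D_\gamma$ is the Dehn twist about $\gamma$ and $x,y$ are
curves crossing $\gamma$, then $d_\gamma(x,D_\gamma^ky)$ tends to infinity
with $|k|$.
\item[(T3)] If $\delta$ is a curve and $d_\gamma(x,\delta)>K$, then $x$
crosses $\delta$ and $d_\delta(x,\gamma)\le K-2$.
\item[(T4)] For given curves $x,y$, only finitely many curves $\gamma$
satisfy $d_\gamma(x,y)>K$.
\end{itemize}
Property (T3) is Behrstock's inequality \cite{Behrstock}. The others are
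in \cite[\S2.4 and Lemma~6.2]{MM}.

A \emph{chain} is a sequence of curves $(\gamma_t)_{t\in\mathbb Z}$, each
crossing the next, such that $d_t(\gamma_{t-1},\gamma_{t+1})\ge4K$ for all
$t$, where $d_t=d_{\gamma_t}$. An arc or curve $x$ is \emph{ahead of} $t$
if it crosses $\gamma_t$ and $d_t(x,\gamma_{t+1})\le K$. It is
\emph{behind} $t$ if it crosses $\gamma_t$ and
$d_t(x,\gamma_{t-1})\le K$. By (T1), an object that is ahead of $t$ cannot
miss one that is behind $t$. We let
$$\pos(x)=1+\sup\{t\mid x\text{ is ahead of }t\}.$$

\begin{lmm}\label{chain}
Let $x,y,y'$ be arcs or curves.
\begin{itemize}
\item[(1)] If $x$ crosses $\gamma_t$ and is not behind $t$, then it is
ahead of every $s<t$. If it crosses $\gamma_t$ and is not ahead of $t$,
then it is behind every $s>t$.
\item[(2)] No curve is ahead of every index, or behind every index.
\item[(3)] If $x$ misses $y$, $y$ is ahead of $t+1$, and $x$ crosses
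$\gamma_t$ or $\gamma_{t+1}$, then $x$ is ahead of $t$.
\item[(4)] If $y$ misses $x$ and $y'$, and $x,y,y'$ have positions
$t,t+1,t+2$, then $x$ misses $\gamma_t$.
\end{itemize}
\end{lmm}

\begin{proof}
Statement (1) follows from (T3) by induction. It implies that $\gamma_s$
is behind every $t>s$, so the curves of the chain are distinct. A curve
$x$ ahead of every index would then satisfy $d_t(x,\gamma_0)\ge2K$ for all
$t>0$, contrary to (T4). By symmetry, this proves (2).

Now suppose that $x$ misses $y$, that $y$ is ahead of $t$ and not behind
$t+1$, and that $x$ is not ahead of $t$. Then
$d_t(y,\gamma_{t+1})\le K-2$, by (T3) if $y$ crosses $\gamma_{t+1}$ and by
(T1) otherwise. If $x$ crossed $\gamma_t$, it would be ahead of $t$ by
(T1). So $x$ misses $\gamma_t$.

This proves (4), since $y'$ is ahead of $t+1$ and hence $y$ is not behind
$t+1$. If (3) failed, the same argument would show that $x$ misses
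$\gamma_t$. Then $x$ would cross $\gamma_{t+1}$ and be behind $t+1$ by
(T1), which is impossible as $x$ misses $y$.
\end{proof}

Suppose that no arc under consideration misses two consecutive curves of
the chain. Then an arc that misses $\gamma_t$ has position $t$, and by (3),
each step of a path of arcs changes the position by at most 1. We call a
step \emph{fast} if it increases the position, and \emph{slow} otherwise.

Our chains come from the following construction. Let $Y$ be a four-holed
sphere, and let $\alpha$ be an arc of $Y$ joining two boundary components
$c$ and $z$. Let $\gamma$ be the curve that cuts off a pair of pants
containing $c$, $z$ and $\alpha$. Let $\ell$ be the arc of this pair of
pants with both ends on $c$, which surrounds $z$. Choose a homeomorphism
$f_0$ of $Y$, equal to the identity on $\partial Y$, such that $f_0\alpha$
misses $\alpha$ and is different from it. Put
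$$f=D_\gamma^Mf_0D_\gamma^M.$$
We call $f$ a \emph{shift} of $(Y,\alpha)$, with \emph{curve} $\gamma$.
The arcs $\alpha$ and $f\alpha$ are distinct and disjoint. We have
$f^{\pm1}\gamma=D_\gamma^{\pm M}f_0^{\pm1}\gamma$, so by (T2),
$(f^t\gamma)$ is a chain when $M$ is large. We can also make
$d_\gamma(x,f^{\pm1}\gamma)\ge4K$ for finitely many given curves $x$
crossing $\gamma$. Recall that no arc of $Y$ misses two distinct curves
of~$Y$.

\begin{fact}\label{gate}
If two disjoint arcs of $Y$ start on $c$ and miss $\gamma$ and $f\gamma$
respectively, then they are $\alpha$ and $f\alpha$, and so both end on
$z$.
\end{fact}

\begin{proof}
The first arc is $\alpha$ or $\ell$, and the second is $f\alpha$ or
$f\ell$. Now $\ell$ cuts off an annulus around $z$. So the only arc from
$c$ to $z$ that misses $\ell$ is $\alpha$, and the only arc from $c$ to
$c$ that cuts off such an annulus and misses $\ell$ is $\ell$ itself. The
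same argument applies to $f\ell$.
\end{proof}

\subsection{Upper bounds: bands}

Let $Z$ be a connected orientable surface with a boundary component $z$. A
\emph{band at $z$} is an arc of $Z$ with both ends on $z$, together with
one of the two intervals of $z$ that it determines, called its
\emph{base}. Two bands are \emph{disjoint} if they can be drawn with
disjoint arcs and disjoint bases. Since $Z$ is orientable, the ends of two
parallel arcs do not alternate on $z$. Hence the two bands carried by one
arc are disjoint.

\begin{fact}\label{connected}
If $Z$ has genus at least 2, any two bands at $z$ are joined by a sequence
of bands, each disjoint from the next.
\end{fact}

\begin{proof}
Any two arcs with both ends on $z$ are joined by a path of such arcs
\cite{Hatcher}, and we have just seen how to change the base. If the ends
of two disjoint arcs do not alternate, these arcs carry disjoint bands. If
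they alternate, cutting along both arcs leaves a connected surface of
positive genus. This surface contains a non-separating arc with both ends
in one of the four intervals of $z$, and we insert that arc between the
two.
\end{proof}

Now let $z$ be a two-sided curve. Let $\alpha$ be an arc that runs from a
boundary component to one side of $z$, and let $B$ be a band on the other
side, disjoint from $\alpha$. Thicken $\alpha$ to a strip, and extend this
strip across a collar of $z$ to the base of $B$. The two long sides of the
strip and the arc of $B$ form a band $\alpha*B$, whose base is the initial
side of the strip. It is defined up to twisting about $z$, and the
notation stands for any of the possible choices.

\begin{fact}\label{glue}
Let $\alpha,\alpha'$ be disjoint arcs ending on one side of $z$. Let
$B,B'$ be disjoint bands on the other side, disjoint from both arcs. For
every choice of $\alpha*B$, some choice of $\alpha'*B'$ is disjoint from
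it. Indeed, the first strip cuts the collar into a disc, in which we draw
the second strip.
\end{fact}

Note that, with the notation of Section~\ref{sec chains}, $\alpha*B$
misses $\ell$ for every band $B$ at $z$ outside $Y$.

\subsection{A loxodromic element without an axis}

\begin{thrm}\label{noaxis}
For every $n\ge4$, there is $\phi\in\Out(F)$ such that $\tau(\phi)=1$ and
$d(S,\phi^pS)>p$ for every vertex $S$ and every $p\ge1$. In particular, no
non-zero power of $\phi$ has a geodesic axis.
\end{thrm}

\begin{proof}
Let $Y$ and $f$ be as in Section~\ref{sec chains}. Glue a one-holed torus
to $Y$ along $z$, and an annulus with $n-4$ crosscaps along the two
boundary components other than $c$ and $z$. The resulting surface $\Sigma$
has boundary $c$ and Euler characteristic $1-n$. With a base point on $z$,
its fundamental group is $F=F_1*_{\langle z\rangle}F_2$, where $F_2$
corresponds to the torus. The twist $D$ about $z$ is the identity on $F_1$
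and conjugation by $z$ on $F_2$. Extend $f$ by the identity outside $Y$.
It fixes $z$ and commutes with $D$. We take $\phi=fD^N$, for a large $N$
chosen below. Note that $\phi^k\ell=f^k\ell$.

Let $B_0,B_1$ be disjoint bands at $z$ in the torus. By Fact~\ref{glue},
there is a path of arcs of the form $f^k\alpha*B_{k\bmod2}$, and its
$k$-th term misses $f^k\ell$. So $\tau(\phi)\le1$. Conversely, take any
path of arcs from $\ell$ to $f^k\ell$. Orient its arcs, and replace each
by its first subarc in $Y$. This gives a path of arcs of $Y$ from position
0 to position $k$ in the chain $(f^t\gamma)$, so it has length at least
$k$. By Proposition~\ref{arcs}, $\tau(\phi)=1$.

We next measure twisting about $z$. Let $z^+,z^-\in\partial F$ be the
attracting and repelling points of $z$. Consider the clopen sets $U$ such
that $z^+\in U$, $z^-\notin U$ and $zU\subseteq U$. For $\xi\ne z^\pm$,
let $\kappa_U(\xi)$ be the largest $k$ with $\xi\in z^kU$, and put
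$$\rho(U,V)=\sup(\kappa_U-\kappa_V)-\inf(\kappa_U-\kappa_V).$$
This is finite, since $z^jU\subseteq V\subseteq z^{-j}U$ for some $j$. It
is a pseudo-metric, invariant under $f$ and $D$. Since $D$ fixes
$\partial F_1$ pointwise and acts as $z$ on $\partial F_2$, we have
$\rho(U,D^kU)\ge|k|$. If $U$ and $V$ are the sides containing $z^+$ of two
edges on the axis of $z$ in one free splitting, then
$z^{j+1}U\subseteq V\subseteq z^jU$ for some $j$, and so $\rho(U,V)\le1$.
Fix $U$, and choose $N>1+\rho(U,fU)$.

Suppose that $d(S,\phi^pS)=p$. The translates of a geodesic from $S$ to
$\phi^pS$ form a bi-infinite path of period $p$. Assume first that $z$ has
positive translation length in every splitting of this path. Let $V$ be
the side containing $z^+$ of an edge on the axis of $z$ in $S$. Passing to
a common refinement at each step, we get $\rho(V,\phi^kV)\le k$ for every
positive multiple $k$ of $p$. Hence
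$$Nk\le\rho(U,D^{Nk}U)\le\rho(U,\phi^kU)+\rho(f^kU,U)
\le k+2\rho(U,V)+k\,\rho(U,fU),$$
which is false for large $k$.

So each period contains a splitting in which $z$ has translation length 0.
By Proposition~\ref{arcs}, for every $k$ there is a path of arcs from
$\ell$ to $f^{pk}\ell$, of length $pk+O(1)$, in which at least $k$ terms
miss $z$. Pass to first subarcs in $Y$. Since the position increases by
$pk$, all but $O(1)$ steps are fast. By Lemma~\ref{chain}(4) and
Fact~\ref{gate}, all but $O(1)$ of these subarcs end on $z$. This is a
contradiction for large $k$.
\end{proof}

\subsection{Translation lengths have no common denominator}

\begin{thrm}\label{denominators}
Let $n\ge14$ be even. There is a constant $C_*$ such that, for every large
enough integer $L$, some fully irreducible $\phi\in\Out(F)$ satisfies
$$L<\tau(\phi)\le L+C_*/L.$$
\end{thrm}

The idea is the following. A path of arcs has two tasks to perform in each
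period, of lengths $L$ and $N$, with $N$ slightly larger than $L$. To
perform the first at full speed, it must cross the surface where the
second one takes place, and it can then advance the second only one step
at a time. It thus accumulates a delay, which it can cancel at the price
of two extra steps. We arrange that a delay of about $N$ is tolerated, but
no more. The price must then be paid, but only once in a number of periods
proportional to $L$.

\subsubsection*{The construction}

Let $\Sigma$ be orientable, of genus $n/2\ge7$, with one boundary
component $c$. Let $X$ be a four-holed sphere in its interior, with
connected complement $W$, and let $\beta$ be an arc of $X$ joining two of
its boundary components $z$ and $z'$. The genus of $W$ is at least 4. In
$W$, choose two arcs $\alpha,\alpha_1$ from $c$ to $z$ and two arcs
$\alpha',\alpha'_1$ from $c$ to $z'$, all disjoint and with non-separating
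union. Let $Y$ and $Y'$ be regular neighborhoods in $W$ of
$c\cup z\cup\alpha\cup\alpha_1$ and of
$c\cup z'\cup\alpha'\cup\alpha'_1$. These are four-holed spheres, and
their complements $Z$ and $Z'$ in $\Sigma$ are connected. They have no
boundary curve in common other than $c$, as one sees by using curves that
cross only $\alpha_1$ or only $\alpha'_1$.

Cutting $W$ along the four arcs leaves a surface of genus at least 2. In
it, take two disjoint one-holed tori, attached along an interval of $z'$
and an interval of $z$ respectively. The first contains two disjoint bands
at $z'$, and the second two disjoint bands at $z$, with bases in these
intervals. We call these four bands \emph{tails}. The tails at $z'$ lie
outside $X\cup Y$, and the tails at $z$ lie outside $X\cup Y'$.

Let $h$ be an orientation-preserving homeomorphism of $\Sigma$ that takes
$(Y,z,\alpha)$ to $(Y',z',\alpha')$. Both $z$ and $hz'$ are
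non-peripheral curves of $Z'$. Composing $h$ with a large power of a
pseudo-Anosov map of $Z'$, we may assume that
\begin{equation}\label{far}
\text{$z$ and $hz'$ are at distance at least 10 in the arc and curve graph
of $Z'$.}
\end{equation}

Let $f$ be a shift of $(Y,\alpha)$, with curve $\gamma$ and arc $\ell$ as
before. Let $g$ be a shift of $(X,\beta)$, with curve $\delta$. Extend
both by the identity, so that they commute. We take the exponents $M$ in
their definitions large with respect to $h$. For integers $L,N\ge2$, let
$$\theta=f^{L-1}g^{N-1},\qquad\phi=\theta h.$$
Put $Y_i=\phi^iY$, $Z_i=\phi^iZ$, $X_i=\phi^iX$ and $z_i=\phi^iz$. The
homeomorphism $\phi^i\theta$ takes
$$(Y,X,Y',hX;\ z,z',hz')\quad\text{to}\quad
(Y_i,X_i,Y_{i+1},X_{i+1};\ z_i,z_{i+1},z_{i+2}).$$
In particular $X_i$ and $X_{i+1}$ both lie in $Z_{i+1}$, and both have
$z_{i+1}$ as a boundary curve. Define
$$\gamma_{iL+j}=\phi^if^j\gamma\quad(0\le j<L),\qquad
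\delta_{iN+j}=\phi^ig^j\delta\quad(0\le j<N).$$
We call the set of indices $iL,\ldots,iL+L-1$ \emph{phase $i$}.

The curves $\gamma$ and $h\gamma$ cross, since they cut off different
pairs of pants containing $c$ in $W$. The curves $\delta$ and $h\delta$
fill $Z'$ by \eqref{far}, and so they cross. At the junction of two
phases, four consecutive curves $\gamma_t$ are the images under
$\phi^i\theta$ of $f\inv\gamma,\gamma,h\gamma,hf\gamma$. The same holds
for the $\delta_s$, with $g$ in place of $f$. Our choice of the exponents
therefore makes $(\gamma_t)$ and $(\delta_s)$ chains, for all $L$ and $N$.

No arc of $\Sigma$ misses two consecutive curves $\gamma_t$. Within a
phase, this is because the two curves fill $Y_i$, which contains $c$. At a
junction, consider the first subarc in $W$ of an arc missing $\gamma$ and
$h\gamma$. It would be one of $\alpha,\ell$ and also one of
$\alpha',h\ell$, and these four arcs are distinct.

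\begin{lmm}\label{iwip}
The outer automorphism induced by $\phi$ is fully irreducible.
\end{lmm}

\begin{proof}
A pseudo-Anosov map of a surface with one boundary component induces a
fully irreducible outer automorphism \cite[\S4]{BH}. So it suffices to
show that $\phi$ has no periodic curve $x$. Suppose that such a curve
crosses some $\gamma_t$. It is not both ahead of and behind $t$, say it is
not behind. By periodicity, the same is true for arbitrarily large
indices, contradicting Lemma~\ref{chain}(1) and (2). So $x$ misses every
$\gamma_t$, and likewise every $\delta_s$. These curves fill each $Y_i$
and each $Z_i$, so $x$ is a boundary curve of both $Y_0$ and $Y_1$. There
is no such curve.
\end{proof}

\subsubsection*{The upper bound}

\begin{lmm}\label{upper}
There is an integer $C_0\ge1$, independent of $L$ and $N$, such that if
$N\ge L>C_0$ and $E=N-L+C_0$, then
$\tau(\phi)\le L+2/\lfloor(N-1)/E\rfloor$.
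\end{lmm}

\begin{proof}
Fix a band $\beta*B_0$ at $z$ in $Z$, where $B_0$ is a tail at $z'$. Its
image under $h$ is a band at $z'$ in $Z'$. Reading $\beta$ backwards, we
also have the bands $\beta*B'$ at $z'$ in $Z'$, where $B'$ is a tail at
$z$. They form two orbits under the twist about $z$, and this twist fixes
some band at $z'$. By Fact~\ref{connected}, there is a constant $C_0$ such
that each of them is joined to $h(\beta*B_0)$ by a sequence of bands of
$Z'$ with at most $C_0$ steps.

For $0\le r<N$, say that an arc has \emph{type} $(i,r)$ if it is the image
under $\phi^if^{L-1}$ of an arc $\alpha*(g^r\beta*B)$, with $B$ a tail at
$z'$. All arcs of type $(i,r)$ miss $\phi^if^{L-1}\ell$, whatever $r$ is.
In particular, two steps lead from any of them to an arc of type
$(i,N-1)$.

We claim that if $r\ge E$, then $L$ steps lead from any arc of type
$(i,r)$ to an arc of type $(i+1,r')$ with $r'\ge r-E$.

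The first step is the image under $\phi^if^{L-1}$ of a step from
$\alpha*(g^r\beta*B)$ to $\alpha'*(g^r\beta*B')$, where $B'$ is a tail at
$z$ and $g^r\beta$ is now read backwards. To see that such a step exists,
note that $\alpha,\alpha',B,B'$ are disjoint in $W$, and use two parallel
copies of $g^r\beta$ in $X$. In the collars of $z$ and $z'$, argue as in
Fact~\ref{glue}.

In the other $L-1$ steps, the arc in $Y_{i+1}$ runs through the arcs
$\phi^{i+1}f^j\alpha$. By Fact~\ref{glue}, it suffices to give an
accompanying sequence of bands at $z_{i+1}$ in $Z_{i+1}$. We describe its
preimage under $\phi^i\theta$, which starts at $g^{r-N+1}\beta*B'$. We
raise the exponent of $g$ by one at each step, alternating the two tails,
and reach a band $\beta*B'$ in $N-1-r$ steps. We then reach
$h(\beta*B_0)$ in $m\le C_0$ steps. There remain
$$r'=(L-1)-(N-1-r)-m\ge r-E$$
steps, in which we move in the same way through bands $h(g^j\beta*B)$, up
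to $j=r'$. This proves the claim.

Starting from type $(i,N-1)$, we can apply the claim
$\lfloor(N-1)/E\rfloor$ times, then spend two steps to restore the value
$r=N-1$, and repeat. The bound follows.
\end{proof}

\subsubsection*{The lower bound}

Say that an arc or curve \emph{cuts} $X_i$ if it crosses a boundary curve
of $X_i$. Let $p_i(x)\in[0,N]$ be the number of indices
$s\in[iN,iN+N-1]$ such that $x$ is ahead of $s$ in the chain $(\delta_s)$.
By Lemma~\ref{chain}(1), $p_{i+1}(x)>0$ implies $p_i(x)=N$. By
Lemma~\ref{chain}(3), the values of $p_i$ on two disjoint objects that cut
$X_i$ differ by at most 1.

\begin{lmm}\label{deadline}
There is an integer $C\ge1$, independent of $L$ and $N$, with the
following properties.
\begin{itemize}
\item[(1)] If an arc $x$ crosses $z_i$ and misses $\gamma_{iL+L-1}$, then
it cuts $X_{i+1}$ and $p_{i+1}(x)\le C$.
\item[(2)] If an arc $y$ crosses $z_{i+2}$ and misses $\gamma_{(i+2)L}$,
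then it cuts $X_i$ and $p_i(y)>N-C$.
\end{itemize}
\end{lmm}

\begin{proof}
Let $\gamma'=\gamma_{iL+L-1}$. This curve meets $Z_{i+1}$ essentially.
Otherwise the pair of pants bounded by $c$, $z_i$ and $\gamma'$ would lie
in $Y_{i+1}$, whereas $z_i$ is non-peripheral in $Z_{i+1}$. The arc $x$
also meets $Z_{i+1}$, since it crosses $z_i$. Now $x$ misses $\gamma'$,
which misses $z_i$. So the components of $x$ and of $\gamma'$ in $Z_{i+1}$
are within distance 2 of $z_i$ in the arc and curve graph of $Z_{i+1}$. By
\eqref{far}, they cross $z_{i+2}$. Thus $x$ and $\gamma'$ both cut
$X_{i+1}$, and $p_{i+1}(x)\le p_{i+1}(\gamma')+1$.

The map $\phi^{-i-1}$ takes $\gamma'$ to $h\inv\gamma$, and the curves
$\delta_s$ of $X_{i+1}$ to $g^j\delta$, $0\le j<N$. The curve
$h\inv\gamma$ does not depend on $L$ or $N$. It cuts $X$, so it misses at
most one curve of the chain $(g^j\delta)_{j\in\mathbb Z}$, and its
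position in that chain is finite by Lemma~\ref{chain}(1) and (2). Being
ahead of an index has the same meaning in the two chains, except for the
last index $j=N-1$. So $p_{i+1}(\gamma')$ is bounded, which proves (1).

Let $\gamma''=\gamma_{(i+2)L}$. Exchanging the roles of $z_i$ and
$z_{i+2}$, we see that $y$ and $\gamma''$ both cut $X_i$, so
$p_i(y)\ge p_i(\gamma'')-1$. The map $(\phi^i\theta)\inv$ takes the curves
$\delta_s$ of $X_i$ to $g^j\delta$, $-N<j\le0$, and it takes $\gamma''$ to
$$h\theta h\gamma=hf^{L-1}h\gamma=(hf^{L-1}h\inv)\,h^2\gamma.$$
The homeomorphism in parentheses is supported in $Y'$, so it fixes every
$g^j\delta$. Hence this curve has the same position in the chain
$(g^j\delta)$ as $h^2\gamma$. As before, that position is finite and
independent of $L$ and $N$. So $N-p_i(\gamma'')$ is bounded, which
proves~(2).
\end{proof}

\begin{lmm}\label{lower}
If $N=L+2C+2$, then $\tau(\phi)>L$.
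\end{lmm}

\begin{proof}
Consider a run of consecutive fast steps for the chain $(\gamma_t)$, and
index its arcs $x_t$ by their positions. Discard three arcs at each end.
By Lemma~\ref{chain}(4), each remaining $x_t$ misses $\gamma_t$, and the
corresponding statement holds for its two neighbors. One of these
neighbors belongs to the same phase $i$ as $x_t$. Applying Fact~\ref{gate}
to their first subarcs in $Y_i$, we find that $x_t$ crosses $z_i$.

Let $e_i=x_{iL+L-1}$ be the last arc of phase $i$, and let
$r_i=p_i(e_i)$. Suppose that the run includes $e_i$ and $x_{(i+2)L}$. All
the arcs from $e_i$ to $e_{i+1}$ cut both $X_i$ and $X_{i+1}$. For $e_i$,
which crosses $z_i$, this follows from Lemma~\ref{deadline}(1), and the
others cross $z_{i+1}$. On these arcs, the function
$$q=p_i+\max(p_{i+1}-1,0)$$
changes by at most 1 at each step. Indeed, if the second term changes,
then $p_{i+1}>0$ at both ends of the step, and $p_i=N$ at both ends.

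By Lemma~\ref{deadline}(1), $q(e_i)\le r_i+C$. By
Lemma~\ref{deadline}(2), applied to the neighbor $x_{(i+2)L}$ of
$e_{i+1}$, we have $q(e_{i+1})\ge N-C+r_{i+1}-1$. Since $L$ steps separate
$e_i$ from $e_{i+1}$, it follows that
$$r_{i+1}\le r_i+L-N+2C+1=r_i-1.$$
As $0\le r_i\le N$, every run of fast steps has length at most
$\Lambda=(N+10)L$.

Now take a path of $m$ steps from $\ell$ to $\phi^k\ell$, of which $s$ are
slow. The position increases by $kL$, so $kL\le m-s$. Moreover
$m-s\le(s+1)\Lambda$. Hence $m\ge kL(1+1/\Lambda)-1$, and
Proposition~\ref{arcs} gives $\tau(\phi)\ge L(1+1/\Lambda)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{denominators}]
Take $N=L+2C+2$. Then $E=2C+2+C_0$ does not depend on $L$, and the theorem
follows from Lemmas~\ref{iwip}, \ref{upper} and~\ref{lower}.
\end{proof}

\begin{crllr}
Let $n\ge14$ be even. The translation lengths in $\FS$ of the fully
irreducible elements of $\Out(F)$ are dense modulo 1. For every $m$, there
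is a fully irreducible $\phi$ such that none of
$\phi,\phi^2,\ldots,\phi^m$ has a geodesic axis.
\end{crllr}

\begin{proof}
Positive powers of a fully irreducible element are fully irreducible, and
$\tau(\phi^p)=p\,\tau(\phi)$. If $0<\tau(\phi)-L<1/m$, these numbers come
within $1/m$ of every point modulo 1, and they are not integers for
$1\le p\le m$.
\end{proof}

\begin{rmrk}
By Proposition~\ref{arcs}, the same statements hold for pseudo-Anosov maps
acting on the arc graph of an orientable surface of genus at least 7 with
one boundary component. Bowditch's theorem thus already fails for this
close relative of the curve graph.
\end{rmrk}

\end{document}
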